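\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{S^{n-1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Minkowski problem and $p$-harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<\infty$, every probability measure on the sphere is the image under the Gauss map of the $p$-harmonic measure of a convex domain, and that the domain is unique up to dilation. We also obtain H\"older stability for bounded domains, and optimal regularity when the measure has a positive H\"older density.
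\end{abstract}

\maketitle

\section{Introduction}

Place a source of unit strength at the origin of $\R^n$, $n\geq2$, and enclose it by an absorbing convex wall. Suppose first that the energy travels along straight rays. At a point $x$ with outer unit normal $\nu(x)$, the wall then receives an amount per unit area proportional to $x\cdot\nu(x)/|x|^n$. In $\R^3$ this is the inverse square law. If the energy is conducted by a medium instead, the flow lines bend, and what arrives at $x$ depends on the shape of the entire wall.

This paper is about designing the wall in the second situation, for media that obey a power law. Fix $1<p<\infty$ and put
\[
\cA(\xi)=|\xi|^{p-2}\xi,\qquad \Delta_pu=\dv\cA(\nabla u).
\]
Let $\cC$ be the class of open convex sets $\Omega\neq\R^n$ containing the origin. They may be unbounded. The potential created by the source is the Green function $G_\Omega$, which solves $-\Delta_pG_\Omega=\delta_0$ in $\Omega$ and vanishes on $\partial\Omega$. After extending it by zero we have
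\begin{equation}\label{eq:omega}
\Delta_pG_\Omega=\omega_\Omega-\delta_0\qquad\text{in }\R^n,
\end{equation}
where $\omega_\Omega$ is a probability measure on $\partial\Omega$, the {\it $p$-harmonic measure} of $\Omega$ with pole at the origin. On a smooth wall it has density $|\nabla G_\Omega|^{p-1}$, and for $p=2$ it is the usual harmonic measure. Sorting the flux according to the orientation of the wall gives a probability measure on the unit sphere,
\begin{equation}\label{eq:mu}
\mu_\Omega(E)=\omega_\Omega\big(\{x\in\partial\Omega:\nu(x)\in E\}\big),\qquad E\subseteq\Sp.
\end{equation}
It does not change when $\Omega$ is dilated.

The Minkowski problem for $p$-harmonic measure reads as follows. Given a Borel probability measure $\mu$ on $\Sp$, is there $\Omega\in\cC$ with
\begin{equation}\label{eq:problem}
\mu_\Omega=\mu,
\end{equation}
and if so, is it unique, and how regular is it? For a polyhedron, the data are the normal to each face and the flux through that face. When $p=n=2$, the Schwarz--Christoffel formula produces the polygon. For $d\mu=f\,d\theta$, and a smooth wall of Gauss curvature $\mathcal K$, the problem becomes
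\begin{equation}\label{eq:pde}
f(\nu)\,\mathcal K=|\nabla G_\Omega|^{p-1}\qquad\text{on }\partial\Omega,
\end{equation}
a Monge--Amp\`ere equation with a nonlocal right hand side.

We answer the three questions for all $n\geq2$ and $1<p<\infty$. Equation \eqref{eq:problem} has a solution for every $\mu$, and the solution is bounded exactly when $\mu$ is not concentrated on a closed hemisphere; see Theorem \ref{thm:existence}. It is unique up to dilation, and it depends continuously on $\mu$; see Theorem \ref{thm:uniqueness}. For bounded domains the dependence is H\"older continuous with respect to the Wasserstein distance; see Theorem \ref{thm:stability}, where we do not claim that the exponent is sharp. Finally, if $f$ is positive and of class $C^{k,\alpha}$, $k\geq0$, then $\partial\Omega$ is of class $C^{k+2,\alpha}$; see Theorem \ref{thm:regularity}.

The method comes from the work of Guti\'errez and Sabra \cite{GS} on reflectors obeying the inverse square law. There too, the prescribed measure has a density that depends on the unknown surface. They write the surface as an envelope of finitely many supporting surfaces, and observe that moving one of these inward can only decrease the energy delivered by the others. They then take the smallest configuration in which no target receives too much, except for one target that is allowed to overshoot. In \cite{GS} this monotonicity holds because the density at a point is determined by the supporting surface through that point. Our starting point is that it is enough for the density to increase with the domain, and that $|\nabla G_\Omega|^{p-1}$ does so. A strict form of the same monotonicity gives uniqueness and stability.

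Section \ref{sec:green} collects the properties of Green functions that we need, and Section \ref{sec:measures} those of the measures \eqref{eq:omega} and \eqref{eq:mu}. Polyhedra are constructed in Section \ref{sec:discrete}. General measures are treated in Section \ref{sec:general}, which also covers a variant in which the flux is attenuated with the distance. Section \ref{sec:regularity} deals with equation \eqref{eq:pde}.

It remains to place these results among earlier ones. The problem was posed and solved for $p=2$ by Jerison \cite{J1,J2}, and we make no claim to existence, uniqueness or smoothness in that case. For $p\neq2$ the closest work is that of Akman and Mukherjee \cite{AM}. They give an existence theorem for measures that have their centroid at the origin and are not supported on a great subsphere. Their flux is generated by a $p$-harmonic function defined near the boundary, not by a Green function with a fixed pole. A different problem, which is variational and invariant under translations, arises from the density $|\nabla U|^p$ with $U$ an exterior potential; see \cite{J3,CNS,AGH}. The construction in \cite{GS} builds on Kochengin and Oliker \cite{KO}, and goes back to Aleksandrov and Pogorelov. Proving uniqueness on the set where one support function lies below the other is also an idea of Aleksandrov. Applying Caffarelli's theory to a nonlocal density, by means of a doubling estimate on slices of the boundary, is an idea of Jerison \cite{J3}.

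To our knowledge, the theorems above are new for $p\neq2$, and the stability estimate is new also for $p=2$.

\section{Green functions}\label{sec:green}

We write $B_s(z)$ for the open ball, $B_s=B_s(0)$, and $r(\Omega)=\dist(0,\partial\Omega)$. The support function of $\Omega$ is $h_\Omega:\Sp\to(0,\infty]$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $p$. The comparison principle, the Harnack inequality and the interior $C^{1,\alpha}$ estimates for $p$-harmonic functions are used freely; see \cite{HKM,Li}. We also quote two more specific results. The first is from \cite{Se} and \cite[Theorems 1.1 and 2.1, Remark 1.6]{KV}.

\begin{prop}\label{prop:pole}
If $\Omega\in\cC$ is bounded, there is exactly one positive $p$-superharmonic function $G_\Omega$ in $\Omega$ that tends to zero on $\partial\Omega$ and satisfies $-\Delta_pG_\Omega=\delta_0$.

If $u$ is positive and $p$-superharmonic near the origin, and $-\Delta_pu=\delta_0$ there, then $x\cdot\nabla u(x)<0$ for all small $x\neq0$. When $p\leq n$, the quotient of two such functions tends to $1$ at the origin.
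\end{prop}

Extended by zero, $G_\Omega$ is $p$-subharmonic away from the origin. So \eqref{eq:omega} defines a nonnegative measure $\omega_\Omega$ on $\partial\Omega$. Testing with a function equal to $1$ near $\overline\Omega$ shows that its mass is $1$. Moreover,
\begin{equation}\label{eq:monotoneG}
G_K\leq G_\Omega\quad\text{if }K\subseteq\Omega,\qquad\qquad
G_{\lambda\Omega}(x)=\lambda^{\frac{p-n}{p-1}}\,G_\Omega(x/\lambda).
\end{equation}
For the inequality, compare $G_K$ with $(1+\varepsilon)G_\Omega$ outside a small ball if $p\leq n$, and test both equations with $(G_K-G_\Omega)^+$ if $p>n$.

The second result combines the Carleson estimate with an estimate of Eremenko and Lewis \cite{EL}; see \cite[Section 2]{LN}.

\begin{prop}\label{prop:boundary}
Let $D=\{x_n>\varphi(x_1,\dots,x_{n-1})\}$, where $\varphi$ is $L$-Lipschitz. There are $\Lambda>2$ and $C$, depending only on $n,p,L$, with the following property. Let $z\in\partial D$, and let $u$ be continuous in $B_{\Lambda s}(z)$, zero outside $D$, and positive and $p$-harmonic in $D\cap B_{\Lambda s}(z)$. Then the three numbers
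\[
(\Delta_pu)\big(B_s(z)\big),\qquad s^{n-p}\,u(z+se_n)^{p-1},\qquad s^{n-p}\sup_{B_s(z)}u^{p-1}
\]
differ by at most a factor $C$.
\end{prop}

For $R>1$ we put $H_R=\{x_n>-1\}\cap B_R$.

\begin{lem}\label{lem:lipschitz}
Let $\Omega\in\cC$ be bounded, with $r(\Omega)=1$. Then $G_\Omega\leq C$ outside $B_{1/2}$, and $|\nabla G_\Omega|\leq C$ a.e.\ outside $B_{3/4}$.
\end{lem}

\begin{proof}
After a rotation, $\Omega\subseteq H_R$ for some $R\geq2$. Apply Proposition \ref{prop:boundary} to $G_{H_R}$, with $z=-e_n$ and $s=1/(4\Lambda)$. Since $\omega_{H_R}$ has mass $1$, we get $G_{H_R}(z+se_n)\leq C$. The Harnack inequality carries this bound to $\partial B_{1/2}$, and the maximum principle carries it to the exterior of $B_{1/2}$. By \eqref{eq:monotoneG} it holds for $G_\Omega$.

Each point of $\partial\Omega$ is touched from outside by a ball $B_{1/8}(y)$. The annulus $1/8<|x-y|<1/4$ does not meet $B_{1/2}$. Comparison with a radial $p$-harmonic function in this annulus gives $G_\Omega\leq C\dist(\cdot,\partial\Omega)$ in $\Omega\setminus B_{1/2}$. The interior gradient estimate finishes the proof.
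\end{proof}

If $\Omega\in\cC$ is unbounded, we define $G_\Omega$ as the increasing limit of $G_{\Omega\cap B_R}$ as $R\to\infty$. By Lemma \ref{lem:lipschitz} the limit is finite away from the origin and obeys the same bounds, and the gradients converge off $\partial\Omega\cup\{0\}$. Hence \eqref{eq:omega} holds, with a measure $\omega_\Omega$ of mass at most $1$, and so does \eqref{eq:monotoneG}. We see in Proposition \ref{prop:tail} that the mass is exactly $1$.

The comparison principle takes the following form, for every $\Omega\in\cC$.

\begin{lem}\label{lem:exterior}
Let $0<s<r(\Omega)$, and let $v\geq0$ be $p$-superharmonic in $\Omega\setminus\{0\}$. If $v\geq G_\Omega$ on $\partial B_s$, then $v\geq G_\Omega$ in $\Omega\setminus B_s$.
\end{lem}

\begin{proof}
Compare $v$ with $G_{\Omega\cap B_R}$ in $(\Omega\cap B_R)\setminus\overline B_s$, and let $R\to\infty$.
\end{proof}

The dilation argument in the next proof is classical for convex rings \cite{Le}.

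\begin{lem}\label{lem:strict}
For $\Omega\in\cC$ we have $x\cdot\nabla G_\Omega<0$ in $\Omega\setminus\{0\}$. If $K\in\cC$ and $K\subsetneq\Omega$, then $G_K<G_\Omega$ in $K\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $G=G_\Omega$. By Proposition \ref{prop:pole} there is $s<r(\Omega)$ such that $x\cdot\nabla G<0$ for $0<|x|\leq s$. Choose $b>0$ with $-x\cdot\nabla G\geq b\,G$ for $s/2\leq|x|\leq s$. Then $G(x/\lambda)\geq\lambda^bG(x)$ for $|x|=s$ and $1\leq\lambda\leq2$. By Lemma \ref{lem:exterior} the same holds in $\Omega\setminus B_s$. Differentiating at $\lambda=1$ gives $-x\cdot\nabla G\geq b\,G>0$ there.

Now $v=G_\Omega-G_K\geq0$ satisfies, in $K\setminus\{0\}$,
\begin{equation}\label{eq:linear}
\dv(A\nabla v)=0,\qquad A=\int_0^1D\cA\big((1-t)\nabla G_K+t\nabla G_\Omega\big)\,dt.
\end{equation}
By the first part, the argument of $D\cA$ never vanishes. So $A$ is positive definite and locally H\"older continuous. Some point of $\partial K$ lies in $\Omega$, and $v>0$ near that point. Since $K\setminus\{0\}$ is connected, the strong maximum principle gives $v>0$.
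\end{proof}

The last lemma of this section is a version of Kato's inequality for measures; compare \cite{BP}.

\begin{lem}\label{lem:kato}
Let $u\leq v$ be locally Lipschitz in an open set $U$, and suppose that $\Delta_pu$ and $\Delta_pv$ are Radon measures in $U$. Then $\Delta_pu\leq\Delta_pv$ on the set $\{u=v\}$.
\end{lem}

\begin{proof}
Let $0\leq\phi\in C_c^\infty(U)$, $\zeta_\varepsilon=\big(1-(v-u)/\varepsilon\big)^+$, and $X=\cA(\nabla v)-\cA(\nabla u)$. Then
\[
\int\phi\,\zeta_\varepsilon\,d(\Delta_pv-\Delta_pu)
=-\int\zeta_\varepsilon\,X\cdot\nabla\phi+\frac1\varepsilon\int_{\{v-u<\varepsilon\}}\phi\,X\cdot\nabla(v-u).
\]
The last term is nonnegative because $\cA$ is monotone. As $\varepsilon\to0$, the function $\zeta_\varepsilon$ decreases to the indicator of $\{u=v\}$, and $X=0$ a.e.\ on this set. Therefore $\int_{\{u=v\}}\phi\,d(\Delta_pv-\Delta_pu)\geq0$.
\end{proof}

\section{Convex domains and flux measures}\label{sec:measures}

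Let $r(\Omega)=1$. Testing \eqref{eq:omega} with a cutoff function and using Lemma \ref{lem:lipschitz}, we get $\omega_\Omega(B_s(z))\leq Cs^{n-1}$ for $z\in\partial\Omega$ and $s\leq1/8$. Consequently
\begin{equation}\label{eq:abscont}
\omega_\Omega\leq C\,\cH^{n-1}|_{\partial\Omega}.
\end{equation}
In particular, the normal $\nu$ exists $\omega_\Omega$-a.e., and \eqref{eq:mu} defines a Borel measure. By \eqref{eq:monotoneG}, we have $\omega_{\lambda\Omega}(\lambda Z)=\omega_\Omega(Z)$ and $\mu_{\lambda\Omega}=\mu_\Omega$.

The next proposition is the monotonicity on which the paper rests.

\begin{prop}\label{prop:monotone}
Let $K\subseteq\Omega$ belong to $\cC$. Then $\omega_K\leq\omega_\Omega$ on $\partial K\cap\partial\Omega$. If $K\neq\Omega$, there is $\kappa<1$ such that
\[
\omega_K\leq\kappa\,\omega_\Omega\qquad\text{on }\partial K\cap\partial\Omega.
\]
One can take $\kappa=\max_{\partial B_s}(G_K/G_\Omega)^{p-1}$, for any $0<s<r(K)$.
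\end{prop}

\begin{proof}
Define $\kappa$ by the last formula. Then $\kappa\leq1$ by \eqref{eq:monotoneG}, and $\kappa<1$ if $K\neq\Omega$ by Lemma \ref{lem:strict}. Lemma \ref{lem:exterior} gives $G_K\leq\kappa^{1/(p-1)}G_\Omega$ outside $B_s$. Both sides vanish on $\partial K\cap\partial\Omega$, so Lemma \ref{lem:kato} applies.
\end{proof}

We now show that little flux reaches the distant part of the wall.

\begin{prop}\label{prop:tail}
There is a nonincreasing function $\tau$ on $(1,\infty)$, depending only on $n$ and $p$ and tending to zero at infinity, such that
\[
\omega_\Omega(B_R)\geq1-\tau(R),\qquad \|\mu_\Omega-\mu_{\Omega\cap B_R}\|\leq2\,\tau(R)
\]
for all $R>1$ and all $\Omega\in\cC$ with $r(\Omega)=1$. Here $\|\cdot\|$ is the total variation. In particular, $\omega_\Omega$ and $\mu_\Omega$ are probability measures.
\end{prop}

\begin{proof}
Put $\tau(R)=\omega_{H_R}(\partial B_R)$ and $K=\Omega\cap B_R$. After a rotation, $K\subseteq H_R$. Proposition \ref{prop:monotone} gives $\omega_K(\partial B_R)\leq\tau(R)$, and also $\omega_K\leq\omega_\Omega$ on $B_R$. So $\omega_K$ and $\omega_\Omega$ both dominate the measure $\omega_K|_{B_R}$, whose mass is at least $1-\tau(R)$. The normals of $K$ and $\Omega$ agree in $B_R$, and the two inequalities follow.

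Applied to $\Omega=H_R$, the first inequality reads
\begin{equation}\label{eq:tau}
\omega_{H_R}\big(\{|x|\geq R'\}\big)\leq\tau(R'),\qquad 1<R'<R.
\end{equation}
Hence $\tau$ is nonincreasing.

Let $R>4$, $G=G_{H_R}$ and $m=\max_{\partial B_{R/2}}G$. Outside $B_{R/2}$, the function $G$ lies below the radial $p$-harmonic function that equals $m$ on $\partial B_{R/2}$ and $0$ on $\partial B_R$, extended by zero. Lemma \ref{lem:kato} then gives
\[
\tau(R)\leq CR^{n-p}m^{p-1}.
\]
Let $s=R/(8\Lambda)$. By the Harnack inequality along $\partial B_{R/2}$, there is $y\in\partial B_{R/2}$ with $G(y)\geq c\,m$ at distance less than $s$ from a point $z$ of the hyperplane $\{x_n=-1\}$. The ball $B_{\Lambda s}(z)$ lies in $\{R/4<|x|<3R/4\}$, so Proposition \ref{prop:boundary} yields
\[
\omega_{H_R}(B_s(z))\geq cR^{n-p}m^{p-1}\geq c\,\tau(R).
\]
Now \eqref{eq:tau} implies $(1+c)\,\tau(R)\leq\tau(R/4)$, and therefore $\tau(R)\to0$.
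\end{proof}

\begin{defi}
We write $\Omega_j\to\Omega$ in $\cC$ if $\Omega_j\cap B_R\to\Omega\cap B_R$ in the Hausdorff distance for every $R$. We let $\cC_1=\{\Omega\in\cC:r(\Omega)=1\}$.
\end{defi}

This convergence is metrizable, and $\cC_1$ is compact by the Blaschke selection theorem \cite{Sch}.

\begin{prop}\label{prop:weak}
If $\Omega_j\to\Omega$ in $\cC$, then $\mu_{\Omega_j}\to\mu_\Omega$ weakly.
\end{prop}

\begin{proof}
By Proposition \ref{prop:tail} we may intersect all the domains with a fixed large ball. Then $(1-\varepsilon_j)\Omega\subseteq\Omega_j\subseteq(1+\varepsilon_j)\Omega$ with $\varepsilon_j\to0$. By \eqref{eq:monotoneG} and the interior estimates,
\begin{equation}\label{eq:Cone}
G_{\Omega_j}\to G_\Omega\qquad\text{in }C^1_{\rm loc}\big(\R^n\setminus(\partial\Omega\cup\{0\})\big).
\end{equation}
Near $\partial\Omega$ the gradients are uniformly bounded, by Lemma \ref{lem:lipschitz}. So $\omega_{\Omega_j}\to\omega_\Omega$ weakly.

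Project these measures radially onto $\Sp$. By \eqref{eq:abscont} the projections have uniformly bounded densities $a_j$ and $a$, and so $a_j\to a$ in the weak$^*$ topology of $L^\infty(\Sp)$. Let $\nu_j(\theta)$ and $\nu(\theta)$ be the normals at the boundary points in the direction $\theta$. A limit of supporting hyperplanes is a supporting hyperplane, so $\nu_j\to\nu$ a.e. For $\phi\in C(\Sp)$ we conclude that
\[
\int\phi\,d\mu_{\Omega_j}-\int\phi\,d\mu_\Omega
=\int\big(\phi(\nu_j)-\phi(\nu)\big)a_j\,d\theta+\int\phi(\nu)(a_j-a)\,d\theta\to0.\qedhere
\]
\end{proof}

\section{Solution of the problem in the discrete case}\label{sec:discrete}

The two statements of this section follow the pattern of Lemma 4.3, Corollary 4.4 and Theorem 4.5 of \cite{GS}, with half-spaces in place of ellipsoids.

\begin{defi}
Let $\theta_1,\dots,\theta_N\in\Sp$ be distinct. For $d\in(0,\infty)^N$ we put
\[
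\Omega_d=\{x:x\cdot\theta_i<d_i\text{ for }1\leq i\leq N\},\qquad F_i(d)=\partial\Omega_d\cap\{x\cdot\theta_i=d_i\},
\]
and $m_i(d)=\omega_{\Omega_d}(F_i(d))$.
\end{defi}

We have $r(\Omega_d)=\min_id_i$. Different faces overlap in a null set, by \eqref{eq:abscont}. Hence
\[
\mu_{\Omega_d}=\sum_{i=1}^Nm_i(d)\,\delta_{\theta_i},\qquad \sum_{i=1}^Nm_i(d)=1.
\]
Each $m_i$ is continuous, by Proposition \ref{prop:weak}. Inequalities and minima of vectors are taken coordinatewise.

\begin{lem}\label{lem:compare}
If $d'\leq d$ and $d'_i=d_i$, then $m_i(d')\leq m_i(d)$. Consequently, for any $d,d'$ and any $i$,
\[
m_i\big(\min(d,d')\big)\leq\max\big(m_i(d),m_i(d')\big).
\]
\end{lem}

\begin{proof}
In the first case $\Omega_{d'}\subseteq\Omega_d$ and $F_i(d')\subseteq F_i(d)$, so Proposition \ref{prop:monotone} applies. For the second statement, compare $\min(d,d')$ with whichever of $d,d'$ has the smaller $i$-th coordinate.
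\end{proof}

\begin{theorem}\label{thm:discrete}
Let $g_1,\dots,g_N$ be positive numbers with sum $1$. Then there is $\bar d\in(0,\infty)^N$ such that $m_i(\bar d)=g_i$ for $1\leq i\leq N$.
\end{theorem}

\begin{proof}
We fix the first face and allow it to overshoot. Let
\[
W=\{d\in(0,\infty)^N:d_1=1,\ m_i(d)\leq g_i\text{ for }2\leq i\leq N\}.
\]
If $d=(1,t,\dots,t)$ with $t>1$, the faces $F_2,\dots,F_N$ lie outside $B_t$, and each receives at most $\tau(t)$. So $d\in W$ for large $t$.

Every $d\in W$ satisfies $m_1(d)\geq g_1$. The face $F_1(d)$ lies outside $B_1$. Thus, if $r=\min_id_i<1$, Proposition \ref{prop:tail} gives $g_1\leq\tau(1/r)$. It follows that the coordinates of the points of $W$ are bounded below by a positive constant.

Let $\bar d_i=\inf_{d\in W}d_i$. By Lemma \ref{lem:compare}, $W$ contains the minimum of any two of its points, so some sequence in $W$ converges to $\bar d$. By continuity, $\bar d\in W$.

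Suppose that $m_i(\bar d)<g_i$ for some $i\geq2$, and decrease $\bar d_i$ slightly. This inequality persists by continuity, and no other $m_j$ increases, by Lemma \ref{lem:compare}. We obtain a point of $W$ whose $i$-th coordinate is less than $\bar d_i$, which is impossible. Hence $m_i(\bar d)=g_i$ for $i\geq2$. The total flux is $1$, so $m_1(\bar d)=g_1$ as well.
\end{proof}

\section{Solution for a general measure $\mu$}\label{sec:general}

\begin{theorem}\label{thm:existence}
Let $n\geq2$ and $1<p<\infty$. For every Borel probability measure $\mu$ on $\Sp$ there is $\Omega\in\cC$ with $\mu_\Omega=\mu$. Such a domain is bounded if and only if $\mu$ is not concentrated on a closed hemisphere.
\end{theorem}

\begin{proof}
Take finitely supported probability measures $\mu_j$ converging weakly to $\mu$. By Theorem \ref{thm:discrete} and a dilation, there are $\Omega_j\in\cC_1$ with $\mu_{\Omega_j}=\mu_j$. A subsequence converges to some $\Omega\in\cC_1$, and $\mu_\Omega=\mu$ by Proposition \ref{prop:weak}.

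If $\Omega$ is unbounded, it contains a ray with some direction $e$, and every outer normal satisfies $\nu\cdot e\leq0$. Suppose now that $\Omega$ is bounded, and let $e\in\Sp$. Let $z$ be the boundary point in the direction $e$. Since $x\cdot\nu\geq r(\Omega)$ on $\partial\Omega$, we have $\nu\cdot e>0$ near $z$. Every neighborhood of $z$ has positive $\omega_\Omega$-measure, by Proposition \ref{prop:boundary}. Therefore $\mu_\Omega(\{\theta\cdot e>0\})>0$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:crossing}
Let $\Omega,\Omega'\in\cC$, and suppose that neither contains the other. Let $K=\Omega\cap\Omega'$, and let $\kappa<1$ be the larger of the constants given by Proposition \ref{prop:monotone} for $K\subsetneq\Omega$ and $K\subsetneq\Omega'$. Then the set $E=\{h_\Omega\leq h_{\Omega'}\}$ satisfies
\[
\mu_\Omega(E)-\mu_{\Omega'}(E)\geq1-\kappa>0.
\]
\end{prop}

\begin{proof}
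Split $\partial K$ into $Z=\partial K\cap\partial\Omega$ and $Z'=\partial K\setminus Z$, and note that $Z'\subseteq\partial\Omega'\cap\Omega$. If $\theta$ is a normal to $\Omega$ at $x\in Z$, then $h_\Omega(\theta)=x\cdot\theta\leq h_{\Omega'}(\theta)$, because $x\in\overline{\Omega'}$. If $\theta$ is a normal to $\Omega'$ at $x\in Z'$, then $h_{\Omega'}(\theta)=x\cdot\theta<h_\Omega(\theta)$, because $x\in\Omega$. Hence
\[
1=\omega_K(Z)+\omega_K(Z')\leq\kappa\big(\omega_\Omega(Z)+\omega_{\Omega'}(Z')\big)\leq\kappa\big(\mu_\Omega(E)+1-\mu_{\Omega'}(E)\big).
\]
Since $\kappa^{-1}-1\geq1-\kappa$, the proposition follows.
\end{proof}

\begin{theorem}\label{thm:uniqueness}
If $\Omega,\Omega'\in\cC$ and $\mu_\Omega=\mu_{\Omega'}$, then $\Omega'=\lambda\Omega$ for some $\lambda>0$. The map $\Omega\mapsto\mu_\Omega$ is a homeomorphism from $\cC_1$ onto the space of Borel probability measures on $\Sp$ with the weak topology.
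\end{theorem}

\begin{proof}
We may assume $r(\Omega)=r(\Omega')=1$. Let $\lambda>1$. Since $\mu_{\lambda\Omega'}=\mu_\Omega$, Proposition \ref{prop:crossing} shows that one of $\Omega$ and $\lambda\Omega'$ contains the other. As $r(\lambda\Omega')>r(\Omega)$, we must have $\Omega\subseteq\lambda\Omega'$. Letting $\lambda\to1$ gives $\Omega\subseteq\Omega'$, and by symmetry $\Omega=\Omega'$.

Together with Theorem \ref{thm:existence} and Proposition \ref{prop:weak}, this shows that the map is a continuous bijection. Its inverse is continuous because $\cC_1$ is compact.
\end{proof}

\subsection{Stability}

In this subsection the constants may also depend on a number $R>1$. We first estimate the gain in Proposition \ref{prop:monotone}.

\begin{lem}\label{lem:gain}
Let $B_{1/R}\subseteq K\subseteq\Omega\subseteq B_R$ be convex domains, and suppose that $h_\Omega(\theta)\geq h_K(\theta)+\delta$ for some $\theta\in\Sp$ and $\delta>0$. Then Proposition \ref{prop:monotone} holds with some $\kappa\leq1-c\,\delta^a$, where $a,c>0$ depend only on $n,p,R$.
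\end{lem}

\begin{proof}
Let $u=G_\Omega$, $w=G_K$, $s=1/(2R)$, and $\eta=\max_{\partial B_s}(u-w)$. The convex domains between $B_{1/R}$ and $B_R$ form a compact family. So, by \eqref{eq:Cone} and Lemma \ref{lem:strict}, $u$ and $w$ are uniformly bounded in $C^{1,\alpha}$ on the shell $s/2\leq|x|\leq3s/2$, and their radial derivatives are at most $-c$ there. Equation \eqref{eq:linear} is therefore uniformly elliptic on the shell, with uniformly H\"older coefficients. The Harnack inequality and the gradient estimate for this linear equation \cite[Chapter 8]{GT} give
\begin{equation}\label{eq:onsphere}
u-w\geq c\,\eta,\qquad|\nabla u-\nabla w|\leq C\eta\qquad\text{on }\partial B_s.
\end{equation}
Thus $\kappa\leq1-c\,\eta$, and it remains to bound $\eta$ from below.

By convexity, the function
\[
Q=|\nabla w|^p+(p-1)|\nabla u|^p-p\,\cA(\nabla u)\cdot\nabla w
\]
is nonnegative. It equals $(p-1)|\nabla u|^p$ a.e.\ in $\Omega\setminus K$. Put $j_u=-\cA(\nabla u)\cdot x/|x|$, and define $j_w$ in the same way. We integrate by parts, using that $u$ and $w$ vanish on $\partial\Omega$ and that $w$ vanishes on $\partial K$. With \eqref{eq:onsphere} this gives
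\begin{equation}\label{eq:energy}
\begin{aligned}
(p-1)\int_{\Omega\setminus K}|\nabla u|^p&\leq\int_{|x|>s}Q\\
&=\int_{\partial B_s}\big(w\,(j_w-j_u)+(p-1)(u-w)\,j_u\big)\leq C\eta.
\end{aligned}
\end{equation}

Choose $y\in\partial\Omega$ with $y\cdot\theta=h_\Omega(\theta)$. For $0<\sigma<1$, the ball with center $(1-\sigma)y$ and radius $\sigma/R$ lies in $\Omega$. For $\sigma=t:=\delta/(4R)$, it also lies in the half-space $\{x\cdot\theta>h_K(\theta)\}$. We have $u(y/2)\geq c$. A Harnack chain of $O(\log(1/t))$ balls along the segment from $y/2$ to $(1-t)y$ then gives $u\geq c\,t^b$ on $B_{t/(2R)}((1-t)y)$, with $b=b(n,p,R)$.

The half-lines issuing from this ball in the direction $\theta$ do not meet $K$, and $u$ vanishes where they leave $\Omega$. Integrating along them, we obtain $\int_{\Omega\setminus K}|\nabla u|\geq c\,t^{n-1+b}$. By H\"older's inequality and \eqref{eq:energy}, $\eta\geq c\,\delta^{p(n-1+b)}$.
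\end{proof}

Let $W_1(\mu,\mu')$ be the supremum of $\int\phi\,d(\mu-\mu')$ over all $1$-Lipschitz functions $\phi$ on $\Sp$.

\begin{theorem}\label{thm:stability}
There are $C,\gamma>0$, depending only on $n,p,R$, such that for all $\Omega,\Omega'\in\cC_1$ contained in $B_R$,
\[
\max_{\Sp}|h_\Omega-h_{\Omega'}|\leq C\,W_1(\mu_\Omega,\mu_{\Omega'})^\gamma.
\]
\end{theorem}

\begin{proof}
The function $\psi=\log(h_\Omega/h_{\Omega'})$ is $2R$-Lipschitz. Let $[t_0,t_1]$ be its range, and $\delta=t_1-t_0$. Both support functions have minimum $1$, so $t_0\leq0\leq t_1$ and $|h_\Omega-h_{\Omega'}|\leq R\delta$. We have
\[
2R\,W_1(\mu_\Omega,\mu_{\Omega'})\geq\int\psi\,d(\mu_{\Omega'}-\mu_\Omega)
=\int_{t_0}^{t_1}\big(\mu_\Omega(\{\psi\leq t\})-\mu_{\Omega'}(\{\psi\leq t\})\big)\,dt.
\]
For $t_0<t<t_1$, neither of $\Omega$ and $e^t\Omega'$ contains the other, and $\{\psi\leq t\}=\{h_\Omega\leq h_{e^t\Omega'}\}$. So the integrand is positive, by Proposition \ref{prop:crossing}.

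Let $t$ be in the middle third of $[t_0,t_1]$, and let $K=\Omega\cap e^t\Omega'$. Each of $h_\Omega$ and $h_{e^t\Omega'}$ exceeds $h_K$ somewhere by at least $\delta/(3R)$. All three domains lie between $B_{1/R^2}$ and $B_{R^2}$. By Proposition \ref{prop:crossing} and Lemma \ref{lem:gain}, the integrand is at least $c\,\delta^a$ for such $t$. Hence $W_1(\mu_\Omega,\mu_{\Omega'})\geq c\,\delta^{a+1}$.
\end{proof}

\subsection{An observation}

As in \cite{GS}, the method does not require that the total energy be known beforehand. Suppose that the flux through each piece of the wall is attenuated by a power of the distance $x\cdot\nu$ from the source to its tangent plane. That is, for $q>0$, consider $d\mu^q_\Omega=h_\Omega^{-q}\,d\mu_\Omega$.

\begin{cor}
Every nonzero finite Borel measure $\mu$ on $\Sp$ equals $\mu^q_\Omega$ for exactly one $\Omega\in\cC$.
\end{cor}

\begin{proof}
On $\partial\Omega$ we have $r(\Omega)\leq x\cdot\nu\leq|x|$. So Proposition \ref{prop:tail} gives
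\begin{equation}\label{eq:massq}
c(n,p,q)\,r(\Omega)^{-q}\leq\mu^q_\Omega(\Sp)\leq r(\Omega)^{-q}.
\end{equation}
The weights $(x\cdot\nu)^{-q}$ are bounded, and they converge a.e.\ together with the normals. The proof of Proposition \ref{prop:weak} therefore applies to $\mu^q_\Omega$.

For $\mu=\sum g_i\delta_{\theta_i}$, let $W$ be the set of all $d$ with $d_i^{-q}m_i(d)\leq g_i$ for every $i$. It contains $(t,\dots,t)$ for large $t$, and it is bounded below by \eqref{eq:massq}. Lemma \ref{lem:compare} holds for $d_i^{-q}m_i(d)$. As in Theorem \ref{thm:discrete}, $W$ has a least element, at which all the inequalities are equalities. A general $\mu$ is obtained by approximation, since \eqref{eq:massq} keeps $r(\Omega_j)$ in a compact subset of $(0,\infty)$.

If $\Omega$ and $\Omega'$ are two solutions, then $\mu_\Omega=h_\Omega^q\,\mu\leq h_{\Omega'}^q\,\mu=\mu_{\Omega'}$ on $\{h_\Omega\leq h_{\Omega'}\}$. By Proposition \ref{prop:crossing} one domain contains the other, say $\Omega\subseteq\Omega'$. Then $\mu_\Omega\leq\mu_{\Omega'}$ everywhere, and these probability measures coincide. By Theorem \ref{thm:uniqueness}, $\Omega'=\lambda\Omega$. Since $\mu^q_{\lambda\Omega}=\lambda^{-q}\mu^q_\Omega$, we get $\lambda=1$.
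\end{proof}

\section{Derivation of the differential equation and regularity}\label{sec:regularity}

In this section $d\mu_\Omega=f\,d\theta$, where $f$ lies between two positive constants. By Theorem \ref{thm:existence}, $\Omega$ is bounded. We normalize $r(\Omega)=1$ and write $G=G_\Omega$, $\omega=\omega_\Omega$. Constants may now depend on $\Omega$ and $f$.

Given $z_0\in\partial\Omega$, rotate it onto the negative $x_n$-axis. Since $B_1\subseteq\Omega$, near $z_0$ the domain is the region above the graph of a convex Lipschitz function $\varphi$, defined on the ball $B'_{1/2}\subset\R^{n-1}$. For $E\subseteq B'_{1/2}$, let $\widehat E$ be the part of the graph over $E$. Let $M\varphi(E)=|\partial\varphi(E)|$ be the Monge--Amp\`ere measure of $\varphi$.

Almost every $\theta\in\Sp$ is a normal at exactly one point $x(\theta)\in\partial\Omega$; see \cite{Sch}. As $\mu_\Omega$ is absolutely continuous, $x=x(\nu(x))$ for $\omega$-a.e.\ $x$. So $\omega$ is the image of $f\,d\theta$ under $\theta\mapsto x(\theta)$. In the coordinates $\theta=\nu_\xi:=(\xi,-1)/\sqrt{1+|\xi|^2}$ this says
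\begin{equation}\label{eq:weakMA}
\omega(\widehat E)=\int_{\partial\varphi(E)}\frac{f(\nu_\xi)}{(1+|\xi|^2)^{n/2}}\,d\xi.
\end{equation}
In particular, $c\,M\varphi(E)\leq\omega(\widehat E)\leq C\,M\varphi(E)$.

At this stage the density of $\omega$ might degenerate, as it does at a corner. We therefore need the theory for doubling measures. A {\it section} of $\varphi$ is a nonempty set $S=\{\varphi<\ell\}$ with $\ell$ affine. We write $tS$ for the dilation of $S$ by the factor $t$ about its centroid. The following result is due to Caffarelli \cite{C2}; see also \cite[Section 7]{J3} and \cite{GH}.

\begin{prop}\label{prop:caffarelli}
Let $\varphi$ be convex in an open ball $B'$. Suppose that $M\varphi(S)\leq C\,M\varphi(\frac12S)$ for all sections $S$ with compact closure in $B'$. If the set where $\varphi$ agrees with a supporting affine function has more than one point, then it has no extreme point in $B'$. If $\varphi$ is strictly convex, then it is of class $C^{1,\beta}$ near each point of $B'$, for some $\beta>0$.
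\end{prop}

A section can be very long and thin, so a Harnack chain cannot compare the values of $G$ along it. We use a homothety of the whole domain instead.

\begin{lem}\label{lem:homothety}
For each $0<t<1$ there is $c>0$ such that
\[
G\big(tx+(1-t)z\big)\geq c\,G(x)\qquad\text{for all }z\in\Omega\text{ and }x\in\Omega\setminus B_{1/2}.
\]
\end{lem}

\begin{proof}
By convexity of $\Omega$, the function $v(x)=G(tx+(1-t)z)$ is positive and $p$-superharmonic in $\Omega$. If $|x|=1/2$, the point $tx+(1-t)z$ is at distance at least $t/2$ from $\partial\Omega$. So $v\geq c\,G$ on $\partial B_{1/2}$, with $c$ independent of $z$. Now apply Lemma \ref{lem:exterior}.
\end{proof}

\begin{prop}\label{prop:doubling}
There are $\varepsilon,C>0$ such that $M\varphi(S)\leq C\,M\varphi(\frac12S)$ for every section $S$ with compact closure in $B'_\varepsilon$.
\end{prop}

\begin{proof}
Let $S=\{\varphi<\ell\}$, let $b$ be its centroid, and let $s=\dist(b,\partial S)\leq\varepsilon$. We use the classical inclusion
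\begin{equation}\label{eq:centroid}
-(S-b)\subseteq(n-1)(S-b).
\end{equation}
It shows that $S$ has width at most $ns$ in some direction. The slope of $\ell$ is a subgradient of $\varphi$, so $\ell-\varphi$ is uniformly Lipschitz. Hence $0<\ell-\varphi\leq Cs$ in $S$.

For $y\in S$ put $y^*=(y,\ell(y)+s)$. The map $y\mapsto y^*$ is affine, and $y^*$ lies above the graph of $\varphi$ at a height between $s$ and $Cs$. If $\varepsilon$ is small, then $y^*\in\Omega\setminus B_{1/2}$. Moreover, Proposition \ref{prop:boundary}, the Harnack inequality and \eqref{eq:weakMA} give
\begin{equation}\label{eq:balls}
c\,s^{n-p}G(y^*)^{p-1}\leq M\varphi\big(B'_{s/4}(y)\big)\leq M\varphi\big(B'_s(y)\big)\leq C\,s^{n-p}G(y^*)^{p-1}.
\end{equation}

Let $m=\sup_{x\in S}G(x^*)$ and $t=1/(2n)$. Take $y\in\frac14S$ and $x\in S$, and define $z$ by $y=tx+(1-t)z$. By \eqref{eq:centroid},
\[
z-b\in\frac{\frac14+t(n-1)}{1-t}\,(S-b)\subseteq S-b.
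\]
Thus $z\in S$ and $y^*=tx^*+(1-t)z^*$. By Lemma \ref{lem:homothety}, $G(y^*)\geq c\,G(x^*)$. Taking the supremum in $x$, we obtain
\begin{equation}\label{eq:center}
G(y^*)\geq c\,m\qquad\text{for all }y\in\tfrac14S.
\end{equation}

Choose a maximal $s$-separated subset of $S$. The balls of radius $s$ about its points cover $S$. Those of radius $s/2$ are disjoint and lie in $2S$, so there are at most $C|S|s^{1-n}$ points. By \eqref{eq:balls},
\[
M\varphi(S)\leq C\,|S|\,s^{1-p}m^{p-1}.
\]
Next choose a maximal $(s/2)$-separated subset of $\frac14S$. It has at least $c|S|s^{1-n}$ points. The balls of radius $s/4$ about them are disjoint and lie in $\frac12S$. By \eqref{eq:balls} and \eqref{eq:center},
\[
M\varphi(\tfrac12S)\geq c\,|S|\,s^{1-p}m^{p-1}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:regularity}
Let $n\geq2$, $1<p<\infty$, and let $\Omega\in\cC$ satisfy $d\mu_\Omega=f\,d\theta$.
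\begin{enumerate}
\item If $f$ lies between two positive constants, then $\Omega$ is bounded and strictly convex, and $\partial\Omega$ is of class $C^{1,\beta}$ for some $\beta>0$.
\item If $f>0$ and $f\in C^{k,\alpha}(\Sp)$, with $k\geq0$ and $0<\alpha<1$, then $\partial\Omega$ is of class $C^{k+2,\alpha}$, its Gauss curvature is positive, and \eqref{eq:pde} holds at every point.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that a supporting hyperplane meets $\partial\Omega$ in more than one point. The intersection is compact and convex, so it has an extreme point $z_0$. In the coordinates at $z_0$, this contradicts Propositions \ref{prop:doubling} and \ref{prop:caffarelli}. So $\Omega$ is strictly convex, and the same propositions complete the proof of (1).

In a $C^{1,\beta}$ domain, $\nabla G$ is H\"older continuous up to the boundary \cite{Li}, and it does not vanish on the boundary, by the Hopf lemma in \cite{MS}. The divergence theorem gives $d\omega=|\nabla G|^{p-1}d\cH^{n-1}$. Then \eqref{eq:weakMA} says that $\varphi$ is an Aleksandrov solution of
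\begin{equation}\label{eq:MA}
\det D^2\varphi=\frac{|\nabla G(y,\varphi(y))|^{p-1}\,\big(1+|D\varphi|^2\big)^{(n+1)/2}}{f(\nu_{D\varphi})},
\end{equation}
which is \eqref{eq:pde} in coordinates.

Under the hypothesis of (2), the right hand side is positive and H\"older continuous. Since $\varphi$ is strictly convex, Caffarelli's estimate \cite[Theorem 2]{C1} gives $\varphi\in C^{2,\gamma}$ for some $\gamma>0$. Near $\partial\Omega$ the equation $\Delta_pG=0$ is uniformly elliptic, because $\nabla G\neq0$. So Schauder theory \cite{GT} shows that $G$ is of class $C^{2,\gamma}$ up to the boundary. The right hand side of \eqref{eq:MA} is now in $C^{0,\alpha}$, and hence $\varphi\in C^{2,\alpha}$.

Finally, suppose that $\partial\Omega$ is of class $C^{j+2,\alpha}$ with $j<k$. Then $G$ is of class $C^{j+2,\alpha}$ up to the boundary, so the right hand side of \eqref{eq:MA} is in $C^{j+1,\alpha}$. Schauder theory for \eqref{eq:MA} gives $\varphi\in C^{j+3,\alpha}$, and (2) follows by induction.
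\end{proof}

The gain of two derivatives cannot be improved. Indeed, if $\Omega$ is bounded and $\partial\Omega$ is of class $C^{k+2,\alpha}$ with positive Gauss curvature, then \eqref{eq:pde} shows that $\mu_\Omega$ has a positive density of class $C^{k,\alpha}$.

\begin{thebibliography}{99}

\bibitem{AGH} M. Akman, J. Gong, J. Hineman, J. Lewis and A. Vogel, \emph{The Brunn--Minkowski inequality and a Minkowski problem for nonlinear capacity}, Mem. Amer. Math. Soc. \textbf{275} (2022), no. 1348.

\bibitem{AM} M. Akman and S. Mukherjee, \emph{On the Minkowski problem for $p$-harmonic measures}, Calc. Var. Partial Differential Equations \textbf{63} (2024), Paper No. 36.

\bibitem{BP} H. Brezis and A. C. Ponce, \emph{Kato's inequality when $\Delta u$ is a measure}, C. R. Math. Acad. Sci. Paris \textbf{338} (2004), 599--604.

\bibitem{C1} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

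\bibitem{C2} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{44} (1991), 965--969.

\bibitem{CNS} A. Colesanti, K. Nystr\"om, P. Salani, J. Xiao, D. Yang and G. Zhang, \emph{The Hadamard variational formula and the Minkowski problem for $p$-capacity}, Adv. Math. \textbf{285} (2015), 1511--1588.

\bibitem{EL} A. Eremenko and J. L. Lewis, \emph{Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{16} (1991), 361--375.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GH} C. E. Guti\'errez and Q. Huang, \emph{Geometric properties of the sections of solutions to the Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. \textbf{352} (2000), 4381--4396.

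\bibitem{GS} C. E. Guti\'errez and A. Sabra, \emph{The reflector problem and the inverse square law}, arXiv:1305.7024.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{J1} D. Jerison, \emph{Harmonic measure in convex domains}, Bull. Amer. Math. Soc. \textbf{21} (1989), 255--260.

\bibitem{J2} D. Jerison, \emph{Prescribing harmonic measure on convex domains}, Invent. Math. \textbf{105} (1991), 375--400.

\bibitem{J3} D. Jerison, \emph{A Minkowski problem for electrostatic capacity}, Acta Math. \textbf{176} (1996), 1--47.

\bibitem{KV} S. Kichenassamy and L. V\'eron, \emph{Singular solutions of the $p$-Laplace equation}, Math. Ann. \textbf{275} (1986), 599--615; erratum, \textbf{277} (1987), 352.

\bibitem{KO} S. A. Kochengin and V. I. Oliker, \emph{Determination of reflector surfaces from near-field scattering data}, Inverse Problems \textbf{13} (1997), 363--373.

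\bibitem{Le} J. L. Lewis, \emph{Capacitary functions in convex rings}, Arch. Rational Mech. Anal. \textbf{66} (1977), 201--224.

\bibitem{LN} J. L. Lewis and K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 765--813.

\bibitem{Li} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{12} (1988), 1203--1219.

\bibitem{MS} H. Mikayelyan and H. Shahgholian, \emph{Hopf's lemma for a class of singular/degenerate PDE-s}, Ann. Acad. Sci. Fenn. Math. \textbf{40} (2015), 475--484.

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Se} J. Serrin, \emph{Isolated singularities of solutions of quasi-linear equations}, Acta Math. \textbf{113} (1965), 219--240.

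\end{thebibliography}

\end{document}
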